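\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\finish}{\begin{flushright}$\square$\end{flushright}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Least area rigidity with partial data]{Uniqueness for the least area rigidity problem with partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A compact Riemannian manifold of any dimension at least three, with strictly mean convex boundary and foliated by minimal discs, is shown to be determined up to isometry by the least areas spanned by regions of its boundary. The metric is smooth, with no analyticity or smallness condition, and the competing manifold need not be foliated. It suffices to deform the regions inside an arbitrarily thin {\it accessible} strip. A corresponding result holds for volumes of maximal hypersurfaces in Lorentzian manifolds.
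\end{abstract}

\section{Introduction}

Let $(M,g)$ be a compact, connected, smooth Riemannian manifold of dimension $n+1\geq3$ with nonempty boundary. Let $D\subset\partial M$ be a {\it region}, that is, an open set with smooth boundary. Consider the least area spanned by $D$, namely
\begin{equation}\label{form:area}
\A_g(D)=\inf\{P_g(E)\,:\,E\subset M,\ \chi_E|_{\partial M}=\chi_D\},
\end{equation}
where $P_g(E)$ is the perimeter of $E$ in the interior of $M$ and the boundary values of the characteristic function $\chi_E$ are taken in the trace sense.

The {\it generalized boundary rigidity problem} asks whether $\A_g$ determines $g$ up to isometry. Some geometric hypothesis is needed, because $g$ can be enlarged on an open set avoided by all least area hypersurfaces without changing $\A_g$. Definition \ref{def:admissible} gives the hypothesis used here, and Definition \ref{def:data} describes the measurements.

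\begin{definition}\label{def:admissible}
The manifold $(M,g)$ is {\it admissible} if its boundary is strictly mean convex, like that of a Euclidean ball. A {\it minimal foliation} of $(M,g)$ is a function $\rho\in C^\infty(M)$, normalized by $\rho(M)=[0,1]$, such that:

$\bullet$ $d\rho\neq0$ in $M$ and the level sets of $\rho$ have zero mean curvature,

$\bullet$ $\rho|_{\partial M}$ has exactly two critical points, both nondegenerate.
\end{definition}

Strictly convex domains in Euclidean or hyperbolic space are foliated by totally geodesic discs. More generally, the level sets of $t$ are minimal for every metric $b(x,t)^2dt^2+k_{ij}(x,t)dx^idx^j$ with $\det k$ independent of $t$, however far it is from a model metric.

\begin{definition}\label{def:data}
Let $\rho\in C^\infty(\partial M)$ and $T>0$. Assume that the only critical point of $\rho$ in $\{\rho<T\}$ is a nondegenerate minimum $p$, with $\rho(p)=0$. Write $D_t=\{y\in\partial M:\rho(y)<t\}$ for $0<t<T$. An open set $\Gamma\subset\partial M$ which meets every $\partial D_t$ is called an {\it accessible part}. Two manifolds with this same boundary {\it have the same data on $\Gamma$} if $\A_{g_1}(D)=\A_{g_2}(D)$ for all regions $D$, in some $C^\infty$ neighbourhood of the family $\{D_t\}$, which coincide with one of the $D_t$ outside a compact subset of $\Gamma$.
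\end{definition}

For a minimal foliation we take $T=1$. Then $\Gamma$ can be any neighbourhood of a curve joining the two critical points. Our main theorem is the following.

\begin{theorem}\label{theo:main}
Let $(M_1,g_1)$, $(M_2,g_2)$ be admissible, of dimension $n+1\geq3$, with $\partial M_1=\partial M_2$. Assume that $(M_1,g_1)$ has a minimal foliation and that the two manifolds have the same data on an accessible part $\Gamma$. Then there is an isometry $\Phi:(M_1,g_1)\to(M_2,g_2)$ which is the identity on $\Gamma$.
\end{theorem}

Nothing is assumed about the topology of $M_2$, and the metrics induced on the boundary are not assumed equal. Near a boundary point no foliation is required.

\begin{theorem}\label{theo:local}
Let $(M_1,g_1)$, $(M_2,g_2)$ be admissible with $\partial M_1=\partial M_2$. If $\A_{g_1}(D)=\A_{g_2}(D)$ for all regions $D$ contained in a neighbourhood of a boundary point $p$, then there is an isometry between neighbourhoods of $p$ in $M_1$ and $M_2$ which is the identity on the boundary.
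\end{theorem}

Both results come from a statement which allows leaves of general topology, and also Lorentzian metrics.

\begin{definition}\label{def:slab}
Let $\Sigma$ be a compact connected smooth $n$-manifold with nonempty boundary, $n\geq2$, and let $I$ be an open interval. A {\it slab metric} is a smooth Riemannian or Lorentzian metric $g$ on $\Sigma\times I$ whose slices $\Sigma\times\{t\}$ are spacelike and have zero mean curvature. If $f\in C^\infty(\partial\Sigma)$ is close to a constant $t\in I$, there is a unique $u_f$ close to $t$, with boundary values $f$, whose graph has zero mean curvature (see Section \ref{section:equations}). The area of this graph is denoted by $a_g(f)$.
\end{definition}

\begin{theorem}\label{theo:slab}
Let $g_1$, $g_2$ be slab metrics of the same signature on $\Sigma\times I$. If $n=2$, assume that $\Sigma$ is diffeomorphic to a planar domain. Let $\Gamma\subset\partial\Sigma$ be nonempty and open. Suppose that $a_{g_1}=a_{g_2}$ on a $C^\infty$ neighbourhood of $I$ in the space $\V:=\R+C_0^\infty(\Gamma)$. Then $g_1=\Phi^\ast g_2$ for a diffeomorphism $\Phi(x,t)=(\phi_t(x),t)$ of $\Sigma\times I$ which is the identity on $\Gamma\times I$.
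\end{theorem}

The problem is a higher dimensional version of Michel's boundary rigidity problem \cite{Mi}, where lengths of geodesics are measured; see \cite{PU,SUV}. It also arises in the AdS/CFT correspondence, where the Ryu--Takayanagi formula \cite{RT} identifies least areas with entanglement entropies.

The closest earlier work is by Alexakis, Balehowsky and Nachman \cite{ABN}. They proved uniqueness for three-dimensional balls swept out by area minimizing discs, when the metric is close to Euclidean or the manifold is sufficiently thin or straight. They also obtained the three-dimensional counterpart of Theorem \ref{theo:local}, and sketched a global result assuming foliations from all directions. A physical argument for two-dimensional extremal surfaces was given by Bao, Cao, Fischetti and Keeler \cite{BCFK}. Higher order linearization was used in \cite{CLLO,CLLT,CLT} to recover a single two-dimensional minimal surface, and in \cite{Nu} for conformally Euclidean metrics. In general dimension, Busch, Liimatainen, Salo and Tzou \cite{BLST} treated conformal perturbations of analytic metrics under an ampleness condition. To our knowledge, Theorem \ref{theo:main} is new in dimension three even for $\Gamma=\partial M$, and no uniqueness theorem for general smooth metrics was known in higher dimensions.

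As in \cite{ABN,BCFK}, the second variation of area leads to a Calder\'on problem on each minimal hypersurface. The solution of that linear problem is quoted here as Theorem \ref{theo:calderon}. For $n=2$ it is due to Imanuvilov, Uhlmann and Yamamoto \cite{IUY}. For $n\geq3$ it is the main theorem of the recent preprint \cite{O}, so our results in ambient dimension at least four depend on that preprint.

The linear theory gives a separate diffeomorphism for each hypersurface and leaves a conformal factor undetermined. The task is to show that these diffeomorphisms are restrictions of one isometry of the ambient manifold. Our tool is the density argument which Brown, Marletta and Reyes \cite{BMR}, following Ammari and Uhlmann \cite{AU}, used for Maxwell equations. There, duality and unique continuation replace special solutions by solutions generated on the accessible part. Here the same argument produces deformations, supported in $\Gamma$, which lift, tilt and bend a minimal hypersurface in any permitted way at a given interior point. Testing the diffeomorphisms against these deformations shows that the image of a point does not depend on the hypersurface through it. This step needs no estimates, and so no smallness.

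Several ingredients have precedents. Comparing the gauges of linearizations at different solutions goes back to Sun and Uhlmann \cite{SU}, and tilting the leaves appears in \cite{ABN,BCFK}. The density argument for jets, and the use of solutions as coordinates, are found in \cite{Ma,LLS,O}. Our use of a contact form is modelled on the classical theory of contact transformations; see \cite{BGG}.

The plan is as follows. Section 2 presents the minimal surface equation and its linearization. Section 3 collects what is needed on least area hypersurfaces. Section 4 proves an integral identity linking the areas to the Calder\'on problem. The density argument is in Section 5, and the three theorems are proved in Section 6.

\vskip 1mm

\noindent{\it Notation}. The interior of a manifold $N$ is $N^\circ$. The volume density of a Riemannian metric $k$ is $dV_k$, and $k^{-1}$ is the dual metric. The Lie derivative along $Y$ is $\mathcal L_Y$. Derivatives with respect to boundary data $f$ are always taken within finite-dimensional subspaces.

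\section{The equations}\label{section:equations}

Let $g$ be a slab metric. Put $\varepsilon=1$ if it is Riemannian and $\varepsilon=-1$ if it is Lorentzian. For a function $u$ on $\Sigma$ which is $C^1$-close to a constant in $I$, let $k$ be the metric induced on its graph, regarded as a metric on $\Sigma$. Let $\nu$ be the unit normal for which
$$
\partial_t=\alpha\nu+\tau,\qquad \alpha>0,\qquad \tau\mbox{ tangent to the graph}.
$$
The area of the graph is $\F(u)=\int_\Sigma L(x,u,du)$, with $L$ smooth and density-valued. Replacing $du$ by $du+s\xi$ at a point changes $k$ into
$$
(\mathrm{Id}+s\,\tau\otimes\xi)^\ast k+\varepsilon s^2\alpha^2\,\xi\otimes\xi .
$$
Taking determinants,
$$
L(x,u,du+s\xi)=\Big(1+s\,\xi(\tau)+\frac{\varepsilon}{2}s^2\alpha^2|\xi|_k^2+\mathcal O(s^3)\Big)dV_k .
$$
Hence the minimal surface equation is elliptic, and the second variation has the form
$$
Q(v,v'):=\varepsilon\F''(u)(v,v')=\int_\Sigma\big(\alpha^2\langle dv,dv'\rangle_k+d(vv')(\beta)+q\,vv'\big)\,dV_k
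$$
for a vector field $\beta$ and a function $q$. The last two terms depend only on the product $vv'$. Expanding the first one gives, for all smooth $\psi,w,w'$,
\begin{equation}\label{form:ground}
Q(\psi w,\psi w')=Q(\psi,\psi ww')+\int_\Sigma\alpha^2\psi^2\langle dw,dw'\rangle_k\,dV_k .
\end{equation}

When the graph of $u$ has zero mean curvature, $v$ is called a {\it Jacobi field} if $Q(v,v')=0$ for all $v'$ vanishing on $\partial\Sigma$. All the slices have zero mean curvature, so $1$ is a Jacobi field at $u\equiv t$. By \eqref{form:ground}, $Q$ is then positive definite on functions vanishing on $\partial\Sigma$. The implicit function theorem in $C^{2,1/2}(\Sigma)$ provides the solution $u_f$ of Definition \ref{def:slab}. By elliptic regularity $u_f(x)$ is smooth in $(f,x)$.

From now on $k$, $\alpha$, $\nu$ and $Q$ refer to $u=u_f$. The derivative $v_f^h:=\partial_su_{f+sh}|_{s=0}$ is the Jacobi field with boundary values $h$. We take $f$ so close to a constant that $\psi_f:=v_f^1$ is positive, and define
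\begin{equation}\label{form:defs}
m:=\alpha\psi_f,\qquad \gamma_f:=m^2k^{-1}dV_k,\qquad w_f^h:=v_f^h/\psi_f .
\end{equation}
Applying \eqref{form:ground} with $\psi=\psi_f$ and $w'|_{\partial\Sigma}=0$, we obtain the following

\begin{lemma}\label{lemma:conductivity}
The function $w=w_f^h$ solves
\begin{equation}\label{form:conductivity}
\mathrm{div}_k(m^2\nabla w)=0\ \mbox{ in }\Sigma,\qquad w|_{\partial\Sigma}=h .
\end{equation}
The velocity of the graphs of $u_{f+sh}$ at $s=0$ has normal component $mw_f^h\,\nu$.
\end{lemma}

\section{The special hypersurfaces}

In this section $(M,g)$ is admissible. If $E$ is a minimizer in \eqref{form:area}, the closure $S$ of its reduced boundary in $M^\circ$ is called a {\it least area hypersurface} of $D$.

We first recall some standard facts. Existence, compactness and interior regularity are in \cite{Gi,Si}. Boundary regularity is due to Hardt and Simon \cite{HS} (see \cite{St} for Riemannian manifolds), and transversality follows from Hopf's lemma and strict mean convexity. Part iii) is Allard's theorem \cite{A72,A75}, and part iv) is the maximum principle of \cite{SW}.

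\begin{proposition}\label{prop:gmt}
i) Every region $D$ has a least area hypersurface $S$. It is stationary away from $\partial D$, and $S\cap\partial M=\partial D$. Near $\partial M$ it is a smooth hypersurface with boundary, transversal to $\partial M$. It is smooth at every interior point where a tangent cone is a finite union of hyperplanes.

ii) If $D_i\to D$ smoothly, then any least area hypersurfaces of the $D_i$ subconverge, as varifolds and in Hausdorff distance, to a least area hypersurface of $D$.

iii) Let $S_i$ be least area hypersurfaces whose boundaries and ambient metrics converge smoothly. If they converge as varifolds, with multiplicity one, to a smooth compact hypersurface with boundary, then they are eventually smooth and converge smoothly.

iv) If $S$ lies on one side of a connected smooth minimal hypersurface $S'$ and touches it at an interior point, then $S'\subset S$.
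\end{proposition}

Perimeter satisfies $P_g(E\cap E')+P_g(E\cup E')\leq P_g(E)+P_g(E')$. Consequently, if $E$, $E'$ are minimizers for $D\subset D'$, then so are $E\cap E'$ and $E\cup E'$, respectively.

\begin{definition}
A region is {\it regular} for $g$ if it has only one least area hypersurface, and this is smooth, connected and strictly stable, meaning that the first Dirichlet eigenvalue of its Jacobi operator is positive.
\end{definition}

Let $\rho$, $p$ and $D_t$ be as in Definition \ref{def:data}, and let $0<t_0<T$.

\begin{lemma}\label{lemma:slab}
Assume that $D_{t_0}$ is regular, with least area hypersurface $S$. Let $\iota_0:\partial\Sigma\times I\to\partial M$, where $t_0\in I$, be an embedding which maps $\partial\Sigma\times\{t\}$ onto $\partial D_t$, and suppose that $\iota_0(\cdot,t_0)$ extends to a diffeomorphism $\Sigma\to S$. After shrinking $I$, the map $\iota_0$ extends to an embedding $\iota:\Sigma\times I\to M$ such that $\iota^\ast g$ is a slab metric.

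For $f$ near $t_0$, let $D_f$ be the region near $D_{t_0}$ bounded by $\iota_0(\mathrm{graph}\,f)$. Then $D_f$ is regular, with least area hypersurface $\iota(\mathrm{graph}\,u_f)$. In particular $\A_g(D_f)=a_{\iota^\ast g}(f)$.
\end{lemma}

\begin{lemma}\label{lemma:small}
For small $t$ the region $D_t$ is regular. Its least area hypersurface is a graph over $\overline{D_t}$ in a collar of $\partial M$, and shrinks to $p$ as $t\to0$.
\end{lemma}

\begin{lemma}\label{lemma:unique}
Assume that $t\mapsto\A_g(D_t)$ is differentiable at $t_0$ and that $D_{t_0}$ has a smooth connected least area hypersurface $S$. Then it has no other least area hypersurface.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lemma:slab}}. By transversality, $\iota_0$ extends to product coordinates on a neighbourhood of $S$. By strict stability and the implicit function theorem, each $f$ near $t_0$ bounds a unique minimal graph near $S$. For constant boundary values $t$, the $t$-derivative of these graphs at $t_0$ is a Jacobi field with positive boundary values. Strict stability implies the maximum principle, so this field is positive. The graphs therefore foliate a neighbourhood of $S$, and we take them as the slices of $\iota$.

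If $f_i\to t_0$, any least area hypersurfaces of the $D_{f_i}$ converge smoothly to $S$, by the uniqueness of $S$ and Proposition \ref{prop:gmt} ii), iii). For large $i$ they are thus the minimal graphs just constructed. Strict stability is an open condition.
\finish

\noindent\textbf{Proof of Lemma \ref{lemma:small}}. Take coordinates $y$ on $\partial M$ with $\rho=|y|^2$ near $p$, and a collar coordinate $r\geq0$. Extend $g$ smoothly to $r<0$. Dilate $(y,r)$ by $t^{-1/2}$ and divide $g$ by $t$. Then $D_t$ becomes the unit ball $B\subset\{r=0\}$, and as $t\to0$ the metrics converge smoothly on compact sets to a constant metric.

Let $S_t$ be any least area hypersurface of $D_t$. Its area is at most that of $D_t$. By the monotonicity formula it stays within a bounded distance of $\partial B$. Any limit current has boundary $\partial B$ and mass at most that of $B$. Hence the limit is $B$ and no mass is lost. By Proposition \ref{prop:gmt} iii), $S_t\to B$ smoothly. So for small $t$ it is a strictly stable graph, and it is unique by the implicit function theorem.
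\finish

\noindent\textbf{Proof of Lemma \ref{lemma:unique}}. Let $E$ be the minimizer bounded by $S$. Suppose that $E'$ is a different minimizer, bounded by $S'$. Replacing $E'$ by $E\cap E'$ or $E\cup E'$, we may assume that one of $E$, $E'$ contains the other.

Take a vector field on $M$, tangent to $\partial M$, whose flow carries $D_{t_0}$ to $D_{t_0+s}$ for small $s$. Let $V>0$ be its component along the outer conormal of $D_{t_0}$. The image of either minimizer has perimeter at least $\A_g(D_{t_0+s})$, with equality at $s=0$. The first variation formula gives
$$
\int_{\partial D_{t_0}}V\cos\vartheta=\frac{d}{dt}\A_g(D_t)\Big|_{t=t_0}=\int_{\partial D_{t_0}}V\cos\vartheta' ,
$$
where $\vartheta,\vartheta'\in(0,\pi)$ are the opening angles of $E$, $E'$ along $\partial D_{t_0}$. These angles are ordered, so they are equal. By Hopf's lemma $S$ and $S'$ coincide near the boundary, and then $S\subset S'$ by Proposition \ref{prop:gmt} iv). The areas are equal, so $S=S'$ and $E=E'$, a contradiction.
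\finish

\section{An integral identity}

The following identity expresses the local Dirichlet-to-Neumann form of the conductivity $\gamma_f$ in terms of the areas. It requires no knowledge of the metric at the boundary.

\begin{proposition}\label{prop:identity}
Let $g$ be a slab metric. For $f$ near a constant in $I$ and $h,h'\in C_0^\infty(\Gamma)$,
$$
\int_\Sigma\gamma_f(dw_f^h,dw_f^{h'})=\varepsilon\big(a_g''(f)(h,h')-a_g''(f)(1,hh')\big).
$$
\end{proposition}

\noindent\textbf{Proof of Proposition \ref{prop:identity}}. Differentiate $a_g(f)=\F(u_f)$ twice. The second derivatives of $u_f$ with respect to $f$ vanish on $\partial\Sigma$, so $\F'(u_f)$ annihilates them. Thus $\varepsilon a_g''(f)(h,h')=Q(v_f^h,v_f^{h'})$ for all $h,h'\in\V$. Since $\psi_f$ is a Jacobi field, $Q(\psi_f,v)$ depends only on the boundary values of $v$. Hence
$$
Q(\psi_f,\psi_fw_f^hw_f^{h'})=Q(v_f^1,v_f^{hh'})=\varepsilon a_g''(f)(1,hh'),
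$$
and the claim follows from \eqref{form:ground}.
\finish

A {\it conductivity} on $\Sigma$ is a smooth, density-valued, positive definite symmetric form on $T^\ast\Sigma$. We quote the following result.

\begin{theorem}[\cite{IUY} for $n=2$, \cite{O} for $n\geq3$]\label{theo:calderon}
Let $\Sigma$ and $\Gamma$ be as in Theorem \ref{theo:slab}. Let $\gamma_1,\gamma_2$ be conductivities on $\Sigma$, and let $w_j^h$ solve $\mathrm{div}(\gamma_j\,dw)=0$ with boundary values $h$. If
$$
\int_\Sigma\gamma_1(dw_1^h,dw_1^{h'})=\int_\Sigma\gamma_2(dw_2^h,dw_2^{h'})\qquad\mbox{for all }h,h'\in C_0^\infty(\Gamma),
$$
then $\gamma_1=\phi^\ast\gamma_2$ for a diffeomorphism $\phi$ of $\Sigma$ which is the identity on $\Gamma$.
\end{theorem}

For $n\geq3$ this is Theorem 1.1 and Corollary 1.2 of \cite{O}, because every conductivity equals $\tilde k^{-1}dV_{\tilde k}$ for a unique Riemannian metric $\tilde k$. For $n=2$ the map $\phi$ is conformal between smooth structures, and so it is smooth up to the boundary.

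\vskip 1mm

\noindent{\it Notation}. Under the hypotheses of Theorem \ref{theo:slab}, let $\U\subset\V$ be an open neighbourhood of $I$ on which the areas agree and \eqref{form:defs} is defined for both metrics. A subscript $j$ refers to $g_j$.

\vskip 1mm

By Proposition \ref{prop:identity} and Theorem \ref{theo:calderon}, for each $f\in\U$ there is a diffeomorphism $\phi_f$ of $\Sigma$ with
\begin{equation}\label{form:gauge}
\phi_f|_\Gamma=\mathrm{Id},\qquad\gamma_{1,f}=\phi_f^\ast\gamma_{2,f},\qquad w_{1,f}^h=w_{2,f}^h\circ\phi_f\quad(h\in\V).
\end{equation}
The last identity follows from the first two. Indeed, $\phi_f$ preserves $\partial\Sigma\setminus\Gamma$, where $h$ is constant, so both sides solve the same Dirichlet problem.

\section{Density and smoothness results}

The first result adapts the density argument of \cite{AU,BMR} to functionals supported at points. In it we fix one metric and one $f$, and write $w^h=w_f^h$.

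\begin{proposition}\label{prop:density}
Let $h$ range over $C_0^\infty(\Gamma)$.

i) At each $x\in\Sigma^\circ$, the $2$-jets of the functions $w^h$ are all the $2$-jets which satisfy the equation in \eqref{form:conductivity} at $x$. In particular, $w^h(x)$ and $dw^h(x)$ can be prescribed arbitrarily. When both vanish, the Hessian can be any symmetric form which is trace-free for $k$.

ii) The functions $w^h$ separate each point of $\Sigma^\circ\cup\Gamma$ from every other point of $\Sigma$.

iii) Near each point of $\Sigma^\circ\cup\Gamma$, some $n$ of them are local coordinates.
\end{proposition}

\begin{proposition}\label{prop:smooth}
The map $\phi_f$ is uniquely determined by \eqref{form:gauge}, and $\phi_f(x)$ is smooth in $(f,x)\in\U\times(\Sigma^\circ\cup\Gamma)$.
\end{proposition}

\begin{lemma}\label{lemma:extension}
Let $N_1$, $N_2$ be compact manifolds with boundary, with Riemannian metrics depending smoothly on a parameter $t$. Let $\phi_t:N_1^\circ\to N_2$ be local isometries, smooth in $(x,t)$. Then $\phi_t(x)$ extends smoothly in $(x,t)$ to all $x\in N_1$.
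\end{lemma}

\noindent\textbf{Proof of Proposition \ref{prop:density}}. Write $P=-\mathrm{div}_k(m^2\nabla\,\cdot\,)$. Let $K$ consist of one or two interior points. Let $\mathcal T$ be a distribution of order at most two, supported in $K$, which annihilates every $w^h$. Solve
$$
P\varphi=\mathcal T\ \mbox{ in }\Sigma,\qquad\varphi|_{\partial\Sigma}=0 .
$$
The solution is smooth away from $K$. By Green's formula,
$$
0=\mathcal T(w^h)=-\int_{\partial\Sigma}h\,m^2\,\partial_N\varphi\qquad\mbox{for all }h\in C_0^\infty(\Gamma),
$$
where $N$ is the outer unit normal. So both Cauchy data of $\varphi$ vanish on $\Gamma$. The set $\Sigma\setminus K$ is connected, and unique continuation \cite{Ar} shows that $\varphi$ is supported in $K$.

Thus $\varphi$ is a finite sum of derivatives of Dirac masses. The elliptic operator $P$ raises the order of such a distribution at each point by exactly two. It follows that $\varphi$ is a combination of Dirac masses, and that $\mathcal T$ is either zero or of order exactly two.

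For $K=\{x\}$, this says that the only functionals annihilating the $2$-jets are the multiples of $w\mapsto Pw(x)$. This proves i). For $K=\{x,y\}$, it excludes $\mathcal T=\delta_x-\delta_y$, so interior points are separated. An interior point is separated from a boundary point $y$ by any $h\geq0$, $h\not\equiv0$, with $h(y)=0$, by the strong maximum principle. A point of $\Gamma$ is separated from other boundary points by $h$ itself. This proves ii).

At interior points iii) follows from i). At $x\in\Gamma$, take $h_1,\dots,h_{n-1}$ which are coordinates on $\partial\Sigma$ near $x$, and $h_n\geq0$, $h_n\not\equiv0$, vanishing near $x$. By Hopf's lemma $dw^{h_n}(x)$ is a nonzero conormal, so the $n$ differentials are independent.
\finish

\noindent\textbf{Proof of Proposition \ref{prop:smooth}}. Uniqueness follows from Proposition \ref{prop:density} ii). Suppose that $f_i\to f$, $x_i\to x\in\Sigma^\circ\cup\Gamma$ and $\phi_{f_i}(x_i)\to y\in\Sigma$. Passing to the limit in \eqref{form:gauge} gives $w_{2,f}^h(y)=w_{2,f}^h(\phi_f(x))$ for all $h$. Hence $y=\phi_f(x)$, and since $\Sigma$ is compact this proves continuity.

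Now choose $h_1,\dots,h_n$ so that the $w_{2,f}^{h_l}$ are coordinates near $\phi_f(x)$. For $(f',x')$ near $(f,x)$, the point $y=\phi_{f'}(x')$ is the nearby solution of the smooth system
$$
w_{2,f'}^{h_l}(y)=w_{1,f'}^{h_l}(x'),\qquad l=1,\dots,n .
$$
The implicit function theorem gives smoothness. At points of $\Gamma$ we first extend the functions smoothly across the boundary.
\finish

\noindent\textbf{Proof of Lemma \ref{lemma:extension}}. Extend the metrics smoothly to closed manifolds containing $N_1$ and $N_2$. Given $x_0\in\partial N_1$ and $t_0$, take $y$ close to $x_0$ on the inward normal geodesic. If $(x,t)$ is near $(x_0,t_0)$ and $x\in N_1^\circ$, the short geodesic from $y$ to $x$ stays in $N_1^\circ$. Therefore
$$
\phi_t(x)=\exp_{\phi_t(y)}\big(d\phi_t(y)\,\exp_y^{-1}x\big),
$$
with the exponential maps of the metrics at parameter $t$. The right hand side is smooth near $(x_0,t_0)$.
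\finish

\section{Proof of uniqueness}

\subsection{Independence of the hypersurface}

Assume the hypotheses of Theorem \ref{theo:slab}. Define two maps from $\U\times\Sigma$ to $\Sigma\times I$ by
$$
X_1(f,x)=(x,u_{1,f}(x)),\qquad X_2(f,x)=\big(\phi_f(x),u_{2,f}(\phi_f(x))\big).
$$
They parametrize the two graphs with boundary values $f$, and they are smooth on $\U\times(\Sigma^\circ\cup\Gamma)$.

In this subsection $k_2$, $m_2$ and $\nu_2$ are pulled back by $\phi_f$. Then \eqref{form:gauge} reads $m_1^2k_1^{-1}dV_{k_1}=m_2^2k_2^{-1}dV_{k_2}$. Hence there is a function $\lambda(f,x)>0$ such that
\begin{equation}\label{form:conformal}
k_2=\lambda^2k_1,\qquad m_2^2\,\lambda^{n-2}=m_1^2 .
\end{equation}
Write $w^h$ for the common function $w_{1,f}^h=w_{2,f}^h\circ\phi_f$. The heart of the proof is the following

\begin{proposition}\label{prop:point}
At every point of $\U\times\Sigma^\circ$ we have $\ker dX_1=\ker dX_2$.
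\end{proposition}

\noindent\textbf{Proof of Proposition \ref{prop:point}}. Tangent vectors to $\U\times\Sigma$ are written $(h,\xi)$, with $h\in\V$ and $\xi\in T\Sigma$. Define a $1$-form by $\theta_{(f,x)}(h,\xi)=w^h(x)$. Reparametrizing a hypersurface does not change its normal velocity. So Lemma \ref{lemma:conductivity} gives
\begin{equation}\label{form:theta}
\theta=\varepsilon\,m_j^{-1}\,g_j(\nu_j,dX_j)\qquad\mbox{for both }j=1,2 .
\end{equation}

Fix $f$. For $h\in\V$ let $\xi_j^h$ be the vector field on $\Sigma^\circ\cup\Gamma$ determined by
$$
dX_j(h,\xi_j^h)=m_jw^h\nu_j ,
$$
and put $Y^h=\xi_1^h-\xi_2^h$. This field is smooth and linear in $h$. At $(f,x)$,
$$
\ker dX_j=\{(h,\xi_j^h(x))\,:\,w^h(x)=0\}.
$$
Thus we must prove that $Y^h$ vanishes at every interior zero of $w^h$.

\vskip 1mm

\noindent{\it Step 1: $Y^h$ depends only on the $1$-jet of $w^h$.} By \eqref{form:theta}, $\theta$ is locally a combination of the differentials of the components of $X_j$. Hence $d\theta$ vanishes on any pair of vectors in $\ker dX_j$. On the other hand, in linear coordinates $f=\sum s_lh_l$ we have $\theta=\sum w^{h_l}ds_l$. So for $Y,Y'\in T\Sigma$,
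$$
d\theta\big(Y,(h,\xi)\big)=dw^h(Y),\qquad d\theta(Y,Y')=0 .
$$

Suppose that $w^h(x)=w^{h'}(x)=0$ at an interior point $x$. Put $Z_j=(h,\xi_j^h(x))$ and $Z_j'=(h',\xi_j^{h'}(x))$. Then $d\theta(Z_j,Z_j')=0$ for $j=1,2$, while $Z_1=Z_2+Y^h$ and $Z_1'=Z_2'+Y^{h'}$. Expanding $d\theta(Z_1,Z_1')$ gives
\begin{equation}\label{form:symmetry}
dw^{h'}(Y^h)=dw^h(Y^{h'})\qquad\mbox{at }x .
\end{equation}
By Proposition \ref{prop:density} i), $dw^{h'}(x)$ is arbitrary. Therefore $Y^h(x)=0$ whenever $w^h(x)=0$ and $dw^h(x)=0$. All $1$-jets occur, so by linearity
\begin{equation}\label{form:Y}
Y^h=B\,dw^h+w^hC\qquad\mbox{in }\Sigma^\circ ,
\end{equation}
for a contravariant $2$-tensor $B$ and a vector field $C$, both independent of $h$. They are smooth, as one sees by choosing locally $n+1$ functions $w^h$ with independent $1$-jets. By \eqref{form:symmetry}, $B$ is symmetric. It remains to show that $B=0$.

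\vskip 1mm

\noindent{\it Step 2: bending the hypersurface.} Let $\chi_s$ be the local flow of $\xi_1^h$, and consider the two families of immersions $X_j(f+sh,\chi_s(\cdot))$. Their velocities at $s=0$ are
$$
m_1w^h\nu_1\qquad\mbox{and}\qquad m_2w^h\nu_2+dX_2(Y^h).
$$
So the derivatives of the induced metrics are
$$
2m_1w^hA_1\qquad\mbox{and}\qquad2m_2w^hA_2+\mathcal L_{Y^h}k_2 ,
$$
where $A_j$ are the second fundamental forms. By \eqref{form:conformal} the two induced metrics are conformal for every $s$. Consequently
\begin{equation}\label{form:killing}
\mathcal L_{Y^h}k_1\ \mbox{ is a multiple of $k_1$ at every interior zero of }w^h .
\end{equation}

Fix $x\in\Sigma^\circ$ and a $k_1$-orthonormal basis $e_1,\dots,e_n$ in which $B(x)$ is diagonal, with entries $b_1,\dots,b_n$. Let $i\neq l$. By Proposition \ref{prop:density} i), choose $h$ so that $w^h(x)=0$, $dw^h(x)=0$ and the Hessian at $x$ is
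$$
H=e_i\otimes e_l+e_l\otimes e_i .
$$
By \eqref{form:Y}, the covariant derivative of $Y^h$ at $x$ is $BH$. Then \eqref{form:killing} says that $BH+HB=(b_i+b_l)H$ is a multiple of the identity. Hence
$$
b_i+b_l=0\qquad\mbox{for all }i\neq l .
$$
If $n\geq3$, this forces $B=0$ and the proof is complete.

\vskip 1mm

\noindent{\it Step 3: the case $n=2$.} Now Step 2 only shows that $B$ is trace-free. Let $z$ be an isothermal coordinate for $k_1$, and write $B=b\,\partial_z\otimes\partial_z+\bar b\,\partial_{\bar z}\otimes\partial_{\bar z}$. With $w=w^h$, formula \eqref{form:Y} shows that the $\partial_z$-component of $Y^h$ is
$$
Y^z=b\,w_z+c\,w,
$$
where $c$ is the $\partial_z$-component of $C$. With $\ell=\log m_1$, equation \eqref{form:conductivity} becomes $w_{z\bar z}=-\ell_{\bar z}w_z-\ell_zw_{\bar z}$. Condition \eqref{form:killing} means that $\partial_{\bar z}Y^z=0$ at the zeros of $w$. At such a point,
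$$
(b_{\bar z}-b\,\ell_{\bar z})\,w_z+(c-b\,\ell_z)\,w_{\bar z}=0 .
$$
By Proposition \ref{prop:density} i), any interior point is a zero of some $w$ for which $w_z$ is a prescribed complex number. So both coefficients vanish identically. This means that
\begin{equation}\label{form:holo}
b/m_1\ \mbox{ is holomorphic},\qquad Y^z=(b/m_1)\,\partial_z(m_1w).
\end{equation}

Take $h\in C_0^\infty(\Gamma)$ with $h\geq0$, $h\not\equiv0$, vanishing on an arc $\Gamma_0\subset\Gamma$. For $x\in\Gamma_0$, the points $X_j(f+sh,x)=(x,f(x))$ do not depend on $s$. Thus $Y^h=0$ on $\Gamma_0$. By Hopf's lemma, $\partial_z(m_1w^h)\neq0$ there. Since $Y^h$ is continuous up to $\Gamma_0$, formula \eqref{form:holo} shows that $b/m_1$ tends to zero on $\Gamma_0$. A holomorphic section with this property vanishes on the connected surface $\Sigma^\circ$. Hence $B=0$.
\finish

\noindent\textbf{Proof of Theorem \ref{theo:slab}}. For constant $f=t$ we have $u_{j,t}\equiv t$. Define $\Phi(x,t)=(\phi_t(x),t)$, so that $X_2=\Phi\circ X_1$ on $I\times\Sigma$. By Proposition \ref{prop:smooth}, $\Phi$ is smooth on $\Sigma^\circ\times I$.

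Fix $(x,t)\in\Sigma^\circ\times I$. By Proposition \ref{prop:density} i), there is a finite-dimensional subspace $V\subset\V$, containing the constants, on which
\begin{equation}\label{form:jets}
f\longmapsto\big(u_{1,f}(x),du_{1,f}(x)\big)
\end{equation}
is a submersion at $f=t$. Near $(t,x)\in V\times\Sigma$, the map $X_1$ is a submersion and $I\times\Sigma$ is a section of it. By Proposition \ref{prop:point}, $X_2$ is constant on its connected local fibres. Therefore
$$
X_2=\Phi\circ X_1\qquad\mbox{near }(t,x)\mbox{ in }V\times\Sigma .
$$

By \eqref{form:jets}, the graphs of $u_{1,f}$ through $(x,t)$, with $f\in V$ near $t$, have as tangent spaces all the hyperplanes near that of the slice. By \eqref{form:conformal}, on each of these hyperplanes $\Phi^\ast g_2$ is a positive multiple of $g_1$. Any two of them share a nonzero spacelike vector, since $n\geq2$. So the multiple is always the same number $\lambda^2=\lambda(t,x)^2$. The hyperplanes cover an open set of vectors, whence
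$$
\Phi^\ast g_2=\lambda^2g_1\qquad\mbox{at }(x,t).
$$

It follows that $d\Phi(\nu_1)=\pm\lambda\nu_2$. Evaluating \eqref{form:theta} on $(1,\xi_1^1)$ gives $m_2=\lambda m_1$. Now \eqref{form:conformal} yields $\lambda^n=1$. Thus $\Phi^\ast g_2=g_1$ on $\Sigma^\circ\times I$.

In particular, each $\phi_t$ is an isometry between the Riemannian metrics induced on the slices. By Lemma \ref{lemma:extension}, $\Phi$ is smooth up to $\partial\Sigma\times I$. It is the identity on $\Gamma\times I$ by \eqref{form:gauge}.
\finish

\subsection{Sweeping out the manifold}

Theorems \ref{theo:main} and \ref{theo:local} are consequences of the next statement, in which only the first metric is subject to a regularity hypothesis.

\begin{proposition}\label{prop:sweep}
Let $(M_1,g_1)$, $(M_2,g_2)$ be admissible, with the same boundary and the same data on $\Gamma$, as in Definition \ref{def:data}. Assume that every $D_t$, $0<t<T$, is regular for $g_1$, with least area hypersurface $\Sigma_t$. Then every $D_t$ is regular for $g_2$, with least area hypersurface $S_t$, say. The sets $W_1=\bigcup\Sigma_t$ and $W_2=\bigcup S_t$ are open, and there is an isometry $\Phi:W_1\to W_2$ which maps $\Sigma_t$ onto $S_t$ and is the identity on $\Gamma\cap W_1$.
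\end{proposition}

\noindent\textbf{Proof of Proposition \ref{prop:sweep}}. By Lemmas \ref{lemma:slab} and \ref{lemma:small}, the $\Sigma_t$ form a smooth family of discs. Call $t$ {\it good} if $D_t$ is regular for $g_2$ and the identity of $\partial D_t$ extends to a diffeomorphism $\Sigma_t\to S_t$. By Lemma \ref{lemma:small}, small values of $t$ are good.

Let $t_0$ be good. Apply Lemma \ref{lemma:slab} to both manifolds, with $\Sigma=\Sigma_{t_0}$ and the same map $\iota_0$. It shows that nearby values are good, and it provides two slab metrics on $\Sigma\times I$. After shrinking $I$, there is a nonempty open set $\Gamma'\subset\partial\Sigma$ with $\iota_0(\Gamma'\times I)\subset\Gamma$. If $f=t+h$ with $h\in C_0^\infty(\Gamma')$, then $D_f$ coincides with $D_t$ outside a compact subset of $\Gamma$. So the hypothesis of Theorem \ref{theo:slab} holds for $\Gamma'$. We obtain an isometry between neighbourhoods of $\Sigma_{t_0}$ and $S_{t_0}$ which maps $\Sigma_t$ onto $S_t$ and is the identity on $\iota_0(\Gamma'\times I)$.

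Two isometries of a connected manifold which agree on an open piece of the boundary have the same differential there, and so they coincide. Also, any two choices of $\Gamma'$ can be replaced by their union. Hence the germ of our isometry along $\Sigma_{t_0}$ does not depend on the choices made, and it is the identity near every point of $\Gamma\cap\partial D_{t_0}$. For the same reason, the isometries obtained from different good values agree along their common leaves.

Next let $t_i$ be good and $t_i\to t_0\in(0,T)$. A subsequence of the $S_{t_i}$ converges to a least area hypersurface $S$ of $D_{t_0}$. The isometries just constructed show that $S_{t_i}$ and $\Sigma_{t_i}$ have the same second fundamental form and the same Jacobi operator. Thus the second fundamental forms of the $S_{t_i}$ are uniformly bounded, and their first Dirichlet eigenvalues have a positive lower bound.

By the curvature bound and the area bound, $S$ is a finite union of smooth graphs near each interior point. By Proposition \ref{prop:gmt} i) and iii), $S$ is smooth and the convergence is smooth up to the boundary. Therefore $S$ is connected and strictly stable, and the identity of $\partial D_{t_0}$ extends to a diffeomorphism $\Sigma_{t_0}\to S$. The function $\A_{g_2}(D_t)=\A_{g_1}(D_t)$ is smooth in $t$, so $S$ is unique by Lemma \ref{lemma:unique}. Hence $t_0$ is good.

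The set of good values is nonempty, open and closed in $(0,T)$, so it is the whole interval. For each metric the minimizers are unique, and hence increase with $t$. Their boundaries locally form a foliation, by Lemma \ref{lemma:slab}. So distinct leaves are disjoint and their union is open. The local isometries therefore combine into a bijective isometry $W_1\to W_2$.
\finish

\noindent\textbf{Proof of Theorem \ref{theo:local}}. Take $\rho=|y|^2$ in boundary coordinates centred at $p$, extended as a positive function elsewhere. Choose $T$ small and $\Gamma=\{\rho<T\}$. By Lemma \ref{lemma:small}, Proposition \ref{prop:sweep} applies. For each metric, the sets enclosed by $D_t$ and its least area hypersurface are neighbourhoods of $p$ which shrink continuously to $p$. Hence $W_j\cup\{p\}$ is a neighbourhood of $p$ in $M_j$. The formula in the proof of Lemma \ref{lemma:extension} extends $\Phi$ smoothly over $p$.
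\finish

\noindent\textbf{Proof of Theorem \ref{theo:main}}. Let $\rho$ be the minimal foliation. It attains the values $0$ and $1$ only at the two critical points $p$, $q$ of $\rho|_{\partial M_1}$. The other level sets $\Sigma_t=\{\rho=t\}$ are transversal to the boundary and form a smooth family. They are discs for small $t$, and hence for all $0<t<1$.

The unit vector field $Z=\nabla\rho/|\nabla\rho|$ is divergence-free. If $E$ is any competitor for $D_t$ and $N$ is the outer unit normal of $\partial M_1$, the divergence theorem gives
$$
P_{g_1}(E)\geq-\int_{D_t}g_1(Z,N)=P_{g_1}(\{\rho<t\}).
$$
So $\Sigma_t$ is a least area hypersurface of $D_t$. It is strictly stable, because the normal speed $1/|\nabla\rho|$ of the leaves solves the Jacobi equation and is positive up to the boundary. Its area is smooth in $t$, so it is unique by Lemma \ref{lemma:unique}. Thus every $D_t$ is regular for $g_1$.

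Proposition \ref{prop:sweep} gives an isometry $\Phi$ from $W_1=M_1\setminus\{p,q\}$ onto an open set $W_2\subset M_2\setminus\{p,q\}$. The leaf $S_t$ is isometric to $\Sigma_t$ and contains $\partial D_t$. So it shrinks to $p$ as $t\to0$ and to $q$ as $t\to1$. It follows that $W_2$ is also closed in the connected set $M_2\setminus\{p,q\}$, and hence equals it. By Lemma \ref{lemma:extension}, $\Phi$ and its inverse extend smoothly over $p$ and $q$, which they fix. The extension is an isometry $M_1\to M_2$ equal to the identity on $\Gamma$.
\finish

\end{document}
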